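\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\eps}{\epsilon}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title[Bounded Orbits of Forced Planar Flows]{Bounded Orbits near
  Non-resonant Equilibria of Aperiodically Forced Planar Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We consider an equilibrium of a planar system driven by an arbitrary
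  minimal flow, e.g., by a quasi-periodic or almost periodic force. We
  prove that if the equilibrium is isolated as an invariant set, then it
  is an attractor or a repeller, or else a non-zero multiple of its
  rotation number lies in the frequency module. This carries a theorem
  of Le Calvez and Yoccoz over from periodic to aperiodic forcing, and
  the gap labelling theorem of Johnson and Moser from linear to
  non-linear equations. In particular, non-resonant equilibria and
  invariant tori of forced Hamiltonian systems with one degree of freedom
  are accumulated by bounded orbits, with no twist, reducibility or
  Diophantine conditions. In place of the fixed point index, the proof
  uses an order relation between unstable and stable continua taken at
  different moments of time.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

This paper is about the dynamics near an equilibrium of a planar system
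which depends on time in a recurrent, but not necessarily periodic, way.
We prove that a single non-resonance condition rules out saddle-like
behavior: unless the equilibrium attracts or repels, each of its
neighborhoods contains another entire trajectory.

To be more precise, the systems in question are skew-product flows on
$\Omega\times\R^2$ over a minimal flow on a compact metric space $\Omega$.
The equilibrium has a rotation number, and the flow on $\Omega$ has a
countable frequency module. We show that when the equilibrium is locally
maximal (i.e., isolated as an invariant set) and is neither an attractor
nor a repeller, the rotation number belongs to the rational span of this
module; see Theorem \ref{thm:main}. For quasi-periodic forcing, every
number in the span does occur. It follows that a non-resonant equilibrium
or invariant torus of a forced area preserving flow is never locally
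maximal (Theorem \ref{thm:area}). It also follows that small bounded
solutions of a non-linear Schr\"odinger equation with recurrent
coefficients exist at all but countably many energies in the spectrum,
whatever the non-linearity is (Theorem \ref{thm:nls}). These results are
derived from a purely topological statement, Theorem \ref{thm:top}.

Our results have two classical predecessors. The first one concerns
periodic forcing. Le Calvez and Yoccoz, \cite{LCY}, showed that a locally
maximal fixed point of an orientation preserving planar homeomorphism,
other than a sink or a source, has non-positive index for some iterate.
Hence such a point cannot be irrationally elliptic. We refer to \cite{Fr}
for a proof via the Conley index, to \cite{RS} for the structure of the
stable and unstable sets, and to \cite{CGP, GG} for related global results
in symplectic dynamics. The second one concerns linear systems. By the gap
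labelling theorem of Johnson and Moser, \cite{JM}, extended to general
$\Omega$ in \cite{Jo}, the rotation number of a uniformly hyperbolic
linear system belongs to the frequency module.

For systems that are both non-linear and aperiodic, the results known to
us require additional structure. KAM theory produces invariant tori near a
quasi-periodically forced elliptic equilibrium, but under smoothness,
non-degeneracy and Diophantine assumptions; see, e.g., \cite{JS}. For
fiberwise holomorphic maps over a circle rotation, Ponce, \cite{Po},
constructed invariant continua generalizing the hedgehogs of
P\'erez-Marco, \cite{PM}. As far as we know, the question whether the
theorem of Le Calvez and Yoccoz has an aperiodic counterpart has been open
even for smooth Hamiltonians forced with two frequencies. The obstacle is
that an aperiodically forced flow has no return map and no periodic
orbits, and so there is no fixed point index to compute.

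The argument consists of three steps. First, we construct continua in the
local stable and unstable sets which cross a given annulus around the
equilibrium. This construction goes back to Birkhoff, \cite{Bi}, and the
way such continua alternate around a point is also central to \cite{RS}
and to the work of Hiraide and Lewowicz on expansive homeomorphisms,
\cite{Hi, Le}. The second and main step is to compare an unstable
continuum at one moment of time with a stable continuum at a later moment.
We show that it makes sense to say which of the two is on the left, and
that the answer depends continuously on the data. Finally, we use
minimality to prove that the number of alternations surviving over a long
time interval is constant on $\Omega$. The surviving alternations then
define a map from $\Omega$ to the circle, and this map labels the rotation
number. The last step is close in spirit to the fact that mode-locking of
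forced circle maps occurs only at resonances; cf.\ \cite{BJ}.

Section \ref{sec:results} contains the definitions, the statements of the
theorems and a discussion of their hypotheses. The order relation is
constructed in Section \ref{sec:order}, and the theorems are proved in
Section \ref{sec:proofs}.

\section{Main results}
\label{sec:results}

\subsection{Conventions and notation}
\label{sec:conventions}

Everywhere below, $\Omega$ is a compact metric space with a continuous
flow $(\omega,t)\mapsto\omega\cdot t$ which is \emph{minimal}, i.e., has
only dense orbits. Then every forward orbit is dense as well. Periodic
forcing corresponds to $\Omega=S^1=\R/\Z$. Quasi-periodic forcing
corresponds to $\Omega=\T^d$ with $\omega\cdot t=\omega+t\alpha$, where
the components of $\alpha$ are rationally independent. The hull of any
almost periodic function is another example.

A \emph{forced flow} is a family of homeomorphisms
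$\varphi^t_\omega\colon\R^2\to\R^2$ such that $\varphi^t_\omega(z)$ is
continuous in $(t,\omega,z)\in\R\times\Omega\times\R^2$ and
$$
\varphi^0_\omega=\mathrm{id},\qquad
\varphi^{s+t}_\omega=\varphi^t_{\omega\cdot s}\circ\varphi^s_\omega,
\qquad \varphi^t_\omega(0)=0.
$$
The curve $t\mapsto\varphi^t_\omega(z)$, $t\in\R$, is a \emph{trajectory}
over $\omega$. It is non-trivial when $z\neq 0$. The origin is
\emph{locally maximal} if it has a neighborhood which contains no
non-trivial trajectory over any $\omega$. It is an \emph{attractor} if it
has a neighborhood $U$ such that $\varphi^t_\omega(z)\to 0$ uniformly on
$\Omega\times U$ as $t\to\infty$. It is a \emph{repeller} if the same is
true as $t\to-\infty$.

We use polar coordinates $(\theta,r)\in S^1\times(0,\infty)$ on
$\R^2\setminus\{0\}$, measuring the angle in full turns. The increment of
$\theta$ along the trajectory of $z\neq 0$ over $\omega$ between the times
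$0$ and $t$ is denoted by $w(\omega,t,z)\in\R$. A forced flow is said to
be \emph{regular} if it extends from $S^1\times(0,\infty)$ to
$S^1\times[0,\infty)$, continuously in all variables. Regular flows arise
in two standard ways.

\begin{Example}[Equilibria]
\label{ex:equil}
Consider the equation $\dot z=F(\omega\cdot t,z)$, where $F$ and
$\partial_zF$ are continuous and $F(\omega,0)=0$. Our results are local,
and so we can cut $F$ off away from the origin. When $F$ is Hamiltonian,
we cut off the Hamiltonian instead. The resulting forced flow is regular.
On the circle $r=0$, it is the action of the linearized flow on rays.
\end{Example}

\begin{Example}[Invariant tori]
\label{ex:tori}
Consider a continuous skew-product flow over $\Omega$ whose fiber is the
cylinder $S^1\times\R$ with coordinates $(\theta,I)$. Assume that it
preserves a continuous graph $I=g(\omega,\theta)$. For $\Omega=\T^d$, this
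graph is an invariant torus of dimension $d+1$. Setting
$\pi r^2=|I-g(\omega,\theta)|$ on either side of the graph, we obtain a
regular forced flow. It is area preserving whenever the original flow is.
\end{Example}

For a regular flow, $w$ extends continuously to $r=0$. Let
$\Theta(\omega,t)$ be its value at the point $\theta=0$ of this circle.
The value at any other point of the circle differs from $\Theta(\omega,t)$
by less than one, and hence
\begin{equation}
\label{eq:quasi}
\big|\Theta(\omega,s+t)-\Theta(\omega,s)-\Theta(\omega\cdot s,t)\big|<1.
\end{equation}
Thus, for every invariant probability measure $\mu$ on $\Omega$, we have
the \emph{rotation number}
$$
\rho(\mu)=\lim_{t\to\infty}\frac1t\int_\Omega\Theta(\omega,t)\,d\mu;
$$
cf.\ \cite{He, JM}. In Example \ref{ex:equil}, it depends only on the
linearized equation.

For a continuous map $\psi\colon\Omega\to S^1$, let
$\Delta_\psi(\omega,t)\in\R$ be the increment of $\psi(\omega\cdot s)$ as
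$s$ goes from $0$ to $t$. Following \cite{Jo, Sc}, we define the
\emph{frequency module} as
$$
\CM(\mu)=\Big\{\int_\Omega\Delta_\psi(\omega,1)\,d\mu \;\Big|\;
\psi\in C(\Omega,S^1)\Big\}\subset\R .
$$
The integral depends only on the homotopy class of $\psi$, and therefore
$\CM(\mu)$ is a countable group. We denote its rational span by
$\Q\CM(\mu)$. A regular flow is called \emph{non-resonant} if
$\rho(\mu)\notin\Q\CM(\mu)$ for at least one $\mu$. In the quasi-periodic
case $\mu$ is unique, and this is the usual condition that
$q\rho\neq\langle k,\alpha\rangle$ for all $k\in\Z^d$ and all
$q\in\N=\{1,2,\dots\}$.

\subsection{Results}
\label{sec:statements}

We start with the theorem for regular flows. Note that no assumption other
than minimality is made about the forcing.

\begin{Theorem}
\label{thm:main}
Let $\varphi$ be a regular forced flow. Assume that the origin is locally
maximal and is neither an attractor nor a repeller. Then there exist
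$q\in\N$ and a continuous map $\psi\colon\Omega\to S^1$ such that
\begin{equation}
\label{eq:main}
q\,\Theta(\omega,t)=\Delta_\psi(\omega,t)+o(t)\quad\text{as }t\to\infty,
\end{equation}
uniformly in $\omega$. In particular, $q\rho(\mu)\in\CM(\mu)$ for every
invariant probability measure~$\mu$.
\end{Theorem}

In contrast with the linear case, arbitrarily large denominators $q$ are
needed.

\begin{Example}[Sharpness]
\label{ex:sharp}
In the quasi-periodic case, every element of $\Q\CM$ can be written as
$\langle k,\alpha\rangle/q$ with $q\geq 3$. Let $\chi^t$ be the flow of
the Hamiltonian $\operatorname{Re}z^q$, cut off radially away from the
origin, and let $R_\theta$ be the rotation by $\theta$. Since $\chi^t$
commutes with $R_{1/q}$, the formula
$$
\varphi^t_\omega=R_{\langle k,\omega+t\alpha\rangle/q}\circ\chi^t\circ
R_{-\langle k,\omega\rangle/q}
$$
defines a smooth Hamiltonian forced flow over $\T^d$. Its rotation number
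is $\langle k,\alpha\rangle/q$. The origin is locally maximal, because
near it $\operatorname{Im}z^q$ is strictly monotone along the non-trivial
orbits of $\chi^t$.
\end{Example}

Our second result is the conservative case of Theorem \ref{thm:main}.

\begin{Theorem}
\label{thm:area}
Let $\varphi$ be a regular, area preserving and non-resonant forced flow.
Then every neighborhood of the origin contains a non-trivial trajectory.
In particular, a non-resonant invariant graph of an area preserving flow
as in Example \ref{ex:tori} is uniformly approximated from each side by
entire trajectories disjoint from it.
\end{Theorem}

Together with Example \ref{ex:sharp}, this determines the rotation numbers
of the locally maximal equilibria of quasi-periodically forced Hamiltonian
systems in the plane. They are exactly the rational linear combinations of
the forcing frequencies.

\begin{Remark}
The frequencies in Theorem \ref{thm:area} may be Liouville. The linearized
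flow need not be reducible and may have positive Lyapunov exponent. On the
other hand, the conclusion is much weaker than that of KAM theory. We do
not claim that the trajectories are recurrent, and we do not control the
points $\omega$ over which they lie. Already for a linear flow with
positive exponent, there are no non-trivial bounded trajectories over
almost every $\omega$.
\end{Remark}

Next, consider the stationary non-linear Schr\"odinger equation
\begin{equation}
\label{eq:nls}
-\ddot u+V(\omega\cdot t)\,u+f(\omega\cdot t,u)=Eu .
\end{equation}
Here $V$, $f$ and $\partial_uf$ are real valued and continuous, and
$f(\omega,0)=\partial_uf(\omega,0)=0$. By minimality, the spectrum
$\Sigma$ of the operator $-d^2/dt^2+V(\omega\cdot t)$ on $L^2(\R)$ is
independent of $\omega$. When $f=0$, a non-trivial bounded solution exists
for some $\omega$ if and only if $E\in\Sigma$; see \cite{Jo}. Outside a
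countable set of energies, this existence statement survives every
non-linear perturbation.

\begin{Theorem}
\label{thm:nls}
There is a countable set $\Sigma_0\subset\Sigma$, independent of $f$, with
the following property. For every $E\in\Sigma\setminus\Sigma_0$, every $f$
and every $\eps>0$, equation \eqref{eq:nls} has, for some $\omega$, a
solution $u\not\equiv 0$ such that $|u|+|\dot u|<\eps$ on all of $\R$.
\end{Theorem}

Finally, here is the topological statement behind these results. As in
\cite{LCY}, the maps are only assumed to be homeomorphisms. In particular,
the flow need not be regular. Note also that the error term is now bounded.

\begin{Theorem}
\label{thm:top}
Let $\varphi$ be a forced flow. Assume that the origin is locally maximal
and is neither an attractor nor a repeller, and let $U$ be a neighborhood
of the origin. Then there exist $q\in\N$, a continuous map
$\psi\colon\Omega\to S^1$ and a constant $c$ with the following property.
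For all $\omega\in\Omega$ and $t\geq c$, there is a point $z\neq 0$ whose
trajectory over $\omega$ stays in $U$ during $[0,t]$ and satisfies
$$
\big|q\,w(\omega,t,z)-\Delta_\psi(\omega,t)\big|\leq c .
$$
\end{Theorem}

\section{The crossing order}
\label{sec:order}

Throughout this section, $\varphi$ and $U$ are as in Theorem
\ref{thm:top}. We construct an order relation between the unstable set
over $\omega$ and the stable set over $\omega\cdot t$. Its properties are
collected in Proposition \ref{prop:order}.

\subsection{Preliminaries: stable and unstable sets}
\label{sec:prelim}

After rescaling, we may assume that the closed unit disk $D$ lies in $U$
and contains no non-trivial trajectory. By compactness, for every
$\delta>0$ there is $T(\delta)>0$ such that, for any trajectory,
\begin{equation}
\label{eq:middle}
r\leq 1\text{ during }[t-T(\delta),\,t+T(\delta)]
\quad\Longrightarrow\quad r<\delta\text{ at time }t .
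\end{equation}
Set $T_0=T(1)$ and fix $a\in(0,1)$ so small that, for any trajectory,
\begin{equation}
\label{eq:a}
r\leq a\text{ at time }t\quad\Longrightarrow\quad
r<1\text{ during }[t-T_0,\,t+T_0].
\end{equation}
We denote the circle $r=a$ by $\Gamma$ and set $T_1=T(a)$.

Let $W^u_\omega$ (resp., $W^s_\omega$) be the set of points whose
trajectories over $\omega$ stay in $D$ for all $t\leq 0$ (resp.,
$t\geq 0$). These sets are the fibers of closed subsets of
$\Omega\times D$, and $W^u_\omega\cap W^s_\omega=\{0\}$. By
\eqref{eq:middle}, the trajectories starting in the sets $W^s_\omega$
converge to the origin uniformly as $t\to\infty$. Furthermore,
\begin{itemize}
\item[(W1)] every point of $W^u_\omega\cap\Gamma$ leaves $D$ at some time
  in $[0,T_1]$;
\item[(W2)] every point of $W^s_\omega$ has $r<a$ at all times
  $t\geq T_1$.
\end{itemize}
These statements, and all those below, have counterparts obtained by
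reversing time and interchanging $u$ and $s$.

We have $W^u_\omega\neq\{0\}$ for some $\omega$. Indeed, otherwise, by
compactness, there is $T$ such that every trajectory staying in $D$ during
$[t-T,t]$ has $r<1$ at time $t$. A trajectory starting close enough to the
origin has $r<1$ during $[0,T]$, and so it can never reach $r=1$. Thus a
fixed neighborhood of the origin lies in all sets $W^s_\omega$, and the
origin is an attractor. Likewise, $W^s_\omega\neq\{0\}$ for some $\omega$.

By a \emph{continuum} we mean a non-empty compact connected set. Recall
that a bounded sequence of continua in the plane has a subsequence
converging to a continuum in the Hausdorff metric. We will need two more
standard facts.
\begin{itemize}
\item[(C1)] If $F$ is a closed proper subset of a continuum $C$, then
  every component of $F$ meets the closure of $C\setminus F$.
\item[(C2)] Let $C$ and $C'$ be disjoint continua in $\R\times[0,1]$.
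  Assume that $C$ contains $(v,0)$ and $(x,1)$, and $C'$ contains $(v',0)$
  and $(x',1)$. Then $\sign(v'-v)=\sign(x'-x)$.
\end{itemize}
The first one is the boundary bumping theorem; see \cite[Chap.~V]{Na}. For
arcs, the second one follows from the Jordan curve theorem. The general
case reduces to this, since $C$ and $C'$ have disjoint path-connected
neighborhoods.

\subsection{Crossings}
\label{sec:crossings}

Let $P=\R\times(0,\infty)$ be the universal covering of
$\R^2\setminus\{0\}$. We write the deck transformation
$(\theta,r)\mapsto(\theta+1,r)$ as $z\mapsto z+1$. The flow lifts to $P$
and commutes with this transformation. We keep the notation
$\varphi^t_\omega$, $W^u_\omega$, $\Gamma$, etc., for the lifted flow and
for the inverse images in $P$.

A \emph{floor} is a parametrized simple closed curve in $\{0<r<a\}$ going
once around the origin, together with a lift $\gamma\colon\R\to P$ such
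that $\gamma(v+1)=\gamma(v)+1$. Floors are given the topology of uniform
convergence. The \emph{round} floors are $\gamma_\eps(v)=(v,\eps)$, where
$0<\eps<a$. ``Below $\gamma$'' means on the same side of $\gamma$ as the
origin. A floor $\gamma$ is \emph{admissible} for $(\omega,t)$ if
$\varphi^s_\omega\gamma:=\varphi^s_\omega\circ\gamma$ is a floor for all
$s\in[0,t]$. When $t$ ranges over a bounded interval, all floors
sufficiently close to the origin are admissible for all $(\omega,t)$.

A \emph{crossing} of $\gamma$ is a continuum which lies in the closed
region between $\gamma$ and $\Gamma$ and meets both of these curves. This
definition makes sense in $\R^2$ and in $P$. For a crossing $C\subset P$,
we call $v\in\R$ a \emph{foot} of $C$ if $\gamma(v)\in C$, and $x\in\R$ a
\emph{head} of $C$ if $(x,a)\in C$. By the Schoenflies theorem, the region
between $\gamma$ and $\Gamma$ in $P$ is a strip. Hence, by (C2), \emph{the
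feet and the heads of two disjoint crossings are ordered in the same way}.

A \emph{$u$-crossing} over $\omega$ is a crossing contained in
$W^u_\omega$, and $s$-crossings are defined similarly. A $u$-crossing and
an $s$-crossing over the same point $\omega$ are always disjoint. Note
also that if $\gamma'$ lies below $\gamma$, then, by (C1), every crossing
of $\gamma'$ contains a crossing of $\gamma$ through any of its points on
$\Gamma$.

The next lemma allows us to move crossings forward in time while keeping
the foot. It holds both in $\R^2$ and in $P$.

\begin{Lemma}[Stretching]
\label{lemma:stretch}
Let $\gamma$ be admissible for $(\omega,t)$, and let $C$ be a continuum in
the closed region between $\gamma$ and $\Gamma$. Assume that $C$ contains
$z=\gamma(v)$ and also a point which leaves $D$ at some time in $[0,t]$.
Then there is a continuum $C_1$, with $z\in C_1\subset C$, such that all
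points of $C_1$ stay in $D$ during $[0,t]$ and $\varphi^t_\omega(C_1)$ is
a crossing of $\varphi^t_\omega\gamma$.
\end{Lemma}

\begin{proof}
The points of $C$ which stay in $D$ during $[0,t]$ form a closed proper
subset of $C$ containing $z$. Let $C_0$ be the component of $z$ in this
subset. By (C1), $C_0$ contains a limit of points which leave $D$. The
trajectory of this limit point has $r=1$ at some time $t^*\in[0,t]$. Since
$r\leq a$ at time $0$, we have $t^*>T_0$ by \eqref{eq:a}. Then $t^*>t-T_0$
by \eqref{eq:middle}. Applying \eqref{eq:a} again, we see that $r>a$ at
time $t$.

Thus the continuum $\varphi^t_\omega(C_0)$ contains $\varphi^t_\omega(z)$
and a point with $r>a$, and it has no points below
$\varphi^t_\omega\gamma$. By (C1), the component of $\varphi^t_\omega(z)$
in $\varphi^t_\omega(C_0)\cap\{r\leq a\}$ meets $\Gamma$. We let $C_1$ be
the inverse image of this component.
\end{proof}

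We refer to $\varphi^t_\omega(C_1)$ as the result of \emph{stretching} $C$
from the foot $v$. By (W1), when $t\geq T_1$, every $u$-crossing of
$\gamma$ over $\omega$ with foot $v$ stretches to a $u$-crossing of
$\varphi^t_\omega\gamma$ over $\omega\cdot t$ with the same foot $v$. In
the same way, $s$-crossings stretch backward in time.

\begin{Lemma}[Existence]
\label{lemma:exist}
Over every $\omega\in\Omega$, every floor has a $u$-crossing and an
$s$-crossing in $\R^2$.
\end{Lemma}

\begin{proof}
It suffices to consider $u$-crossings and round floors. Let $\Omega^u$ be
the set of points over which every round floor has a $u$-crossing. Taking
Hausdorff limits, we see that $\Omega^u$ is closed. By stretching,
$\Omega^u\cdot t\subset\Omega^u$ for all $t\geq T_1$. Due to minimality,
it remains to check that $\Omega^u\neq\emptyset$.

Some unstable set contains a point other than the origin, and this point
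must eventually leave $D$. Shifting time, we obtain a trajectory $z(t)$
over some $\omega$ such that $z(0)\notin D$ and $z(t)\to 0$ as
$t\to-\infty$. Fix $\eps\in(0,a)$ and take $T$ so large that $|z(-T)|<a$.
Choose $\eta<|z(-T)|$ so small that $\gamma_\eta$ is admissible for
$(\omega\cdot(-T),T)$ and its time-$T$ image lies below $\gamma_\eps$. Now
stretch the radial segment joining $\gamma_\eta$ to $z(-T)$. The result
contains a crossing of $\gamma_\eps$ whose points, taken over $\omega$,
stay in $D$ during $[-T,0]$. A Hausdorff limit of these crossings as
$T\to\infty$ is a $u$-crossing. Hence $\omega\in\Omega^u$.
\end{proof}

\begin{Lemma}[Compactness]
\label{lemma:compact}
Every $u$-crossing in $\R^2$ lifts to a $u$-crossing in $P$. Furthermore,
let $\omega_i\to\omega$, let $\gamma^i$ be floors converging to a floor
$\gamma$, and let $C_i\subset P$ be a $u$-crossing of $\gamma^i$ over
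$\omega_i$ with head $x_i$ and foot $v_i$. Assume that $x_i\to x$. Then,
along a subsequence, $v_i\to v$ and $C_i$ converges to a $u$-crossing of
$\gamma$ over $\omega$ with head $x$ and foot $v$. The same is true for
$s$-crossings.
\end{Lemma}

\begin{proof}
Pick a round floor $\gamma_\eps$ below $\gamma$ and below all $\gamma^i$.
It has an $s$-crossing over $\omega$, which is disjoint from the compact
set $W^u_\omega$. Therefore, the boundary circles of the annulus
$\{\eps\leq r\leq a\}$ can be joined by a smooth properly embedded arc
disjoint from $W^u_\omega$. This arc is also disjoint from
$W^u_{\omega_i}$ for large $i$. Its complement in the annulus is simply
connected and lifts to a union of disjoint translates of one bounded set.
This proves the first assertion. It also shows that the sequence $C_i$,
and with it the sequence $v_i$, is bounded. It remains to pass to a
Hausdorff limit. The limit has no points strictly below $\gamma$, because
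a neighborhood of such a point lies below $\gamma^i$ for all large $i$.
\end{proof}

From now on, all crossings are taken in $P$. Let $X_\omega(\gamma)$ be the
set of heads of the $u$-crossings of $\gamma$ over $\omega$. This is a
non-empty closed subset of $\R$, invariant under integer translations, and
it can only shrink when $\gamma$ is replaced by a floor below it. Define
$Y_\omega(\gamma)$ in the same way using $s$-crossings, and set
$$
X_\omega=\bigcap_\gamma X_\omega(\gamma),\qquad
Y_\omega=\bigcap_\gamma Y_\omega(\gamma).
$$
It is enough to intersect over the round floors. Hence $X_\omega$ and
$Y_\omega$ are non-empty and invariant under integer translations. By
Lemma \ref{lemma:compact}, they are the fibers of closed subsets $X$ and
$Y$ of $\Omega\times\R$.

\subsection{The order and its continuation}
\label{sec:sign}

Let $t\geq T_1$, let $\gamma$ be admissible for $(\omega,t)$, and let
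$$
x\in X_\omega(\gamma)\quad\text{and}\quad
y\in Y_{\omega\cdot t}(\varphi^t_\omega\gamma).
$$
Choose a $u$-crossing $C$ of $\gamma$ over $\omega$ with head $x$ and some
foot $v$. Choose an $s$-crossing $C'$ of $\varphi^t_\omega\gamma$ over
$\omega\cdot t$ with head $y$ and some foot $v'$. Stretch $C$ forward from
$v$ and let $x^+$ be a head of the result. Stretch $C'$ backward from $v'$
and let $y^-$ be a head of the result. Applying (C2) at the times $0$ and
$t$, we see that $v\neq v'$ and
\begin{equation}
\label{eq:sign}
\sign(v'-v)=\sign(y^--x)=\sign(y-x^+).
\end{equation}
The second expression does not involve $(C,v)$, and the third one does not
involve $(C',v')$. Thus the common value is independent of all choices. We
denote it by
$$
\sigma^\gamma_{\omega,t}(x,y)\in\{\pm1\}.
$$

This function is continuous in $(\omega,t,\gamma,x,y)$ on its domain.
Indeed, for a convergent sequence in the domain, Lemma
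\ref{lemma:compact} shows that the feet converge along a subsequence to
feet $v$ and $v'$ for the limit data, and $v\neq v'$. As a consequence,
\emph{the sign does not change along a continuous path of admissible
floors, as long as it is defined}.

When $x\in X_\omega$ and $y\in Y_{\omega\cdot t}$, the sign is defined for
every admissible floor, and we set
$$
\sigma_{\omega,t}(x,y)=\sigma^{\gamma_\eps}_{\omega,t}(x,y)
\quad\text{for any sufficiently small }\eps>0.
$$
For any fixed $s\in\R$, we could equally well use here the floor
$\varphi^s_{\omega\cdot(-s)}\gamma_\eps$, which is round at time $-s$
rather than at time $0$. For small $\eps$, it is connected to
$\gamma_\eps$ through admissible floors by moving $s$ to $0$. In
particular, the construction is symmetric under the time reversal, up to
an overall sign.

\begin{Proposition}
\label{prop:order}
The functions
$\sigma_{\omega,t}\colon X_\omega\times Y_{\omega\cdot t}\to\{\pm1\}$,
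where $t\geq T_1$, have the following properties.
\begin{itemize}
\item[(O1)] $\sigma_{\omega,t}(x,y)$ is continuous in $(\omega,t,x,y)$.
\item[(O2)] $\sigma_{\omega,t}(x,y)$ is non-increasing in $x$,
  non-decreasing in $y$, and equal to $\sigma_{\omega,t}(x+1,y+1)$.
\item[(O3)] For every $(\omega,t)$, there is a point $z\in\Gamma$ whose
  trajectory over $\omega$ stays in $D$ during $[0,t]$ and such that, for
  $\Xi(\omega,t):=w(\omega,t,z)$,
  $$
  \sigma_{\omega,t}(x,y)=\sign\big(y-x-\Xi(\omega,t)\big)
  \quad\text{whenever}\quad |y-x-\Xi(\omega,t)|\geq 2.
  $$
\item[(O4)] Let $s,t\geq T_1$. For every $x\in X_\omega$, there is
  $x'\in X_{\omega\cdot s}$ with
  $$
  \sigma_{\omega,s+t}(x,\cdot)=\sigma_{\omega\cdot s,t}(x',\cdot).
  $$
  For every $y\in Y_{\omega\cdot(s+t)}$, there is
  $y'\in Y_{\omega\cdot s}$ with
  $$
  \sigma_{\omega,s+t}(\cdot,y)=\sigma_{\omega,s}(\cdot,y').
  $$
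\end{itemize}
\end{Proposition}

The function $\Xi$ need not be continuous. However, it is bounded when $t$
is bounded, since $z$ lies on the circle $\Gamma$.

\begin{proof}
Property (O1) follows from the continuity of $\sigma^\gamma_{\omega,t}$,
because one round floor can be used for all $\omega$ and all $t$ in a
bounded interval. Property (O2) is clear from \eqref{eq:sign}.

Let us prove (O3). Fix a small round floor $\gamma$ and $x_0\in X_\omega$.
Let $C$ be a $u$-crossing of $\gamma$ over $\omega$ with head $x_0$ and
foot $v$. Let $C'$ be an $s$-crossing of $\gamma$ over the same point
$\omega$, translated to have a head $x_1\in(x_0,x_0+1)$. By (C2), any foot
$v'$ of $C'$ lies in $(v,v+1)$. Let $x_2\leq x_0+1$ be the first number to
the right of $x_1$ with $(x_2,a)\in W^u_\omega$. By (W1), the point
$(x_2,a)$ leaves $D$ at some time in $[0,t]$, and so do all nearby points.
Hence there is a segment
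$$
J=[x_1,x_3]\times\{a\},\qquad x_1<x_3<x_2,
$$
whose right end point leaves $D$ at some time in $[0,t]$. The continuum
$C'\cup J$ is disjoint from $W^u_\omega$, and thus from $C$ and $C+1$.

Stretch $C$ from $v$ and $C'\cup J$ from $v'$, and let $x_0^+$ and $x^*$
be heads of the resulting crossings. The second crossing is disjoint from
the first one and from its translate by $1$. Therefore, by (C2),
$$
x_0^+<x^*<x_0^++1.
$$
We have $(x^*,a)=\varphi^t_\omega(z)$ for some point $z\in C'\cup J$ which
stays in $D$ during $[0,t]$. By (W2), $z\notin C'$. Thus $z\in J$, and its
$\theta$-coordinate lies in $(x_0,x_0+1)$. Setting $\Xi=w(\omega,t,z)$, we
obtain
$$
|x_0^+-x_0-\Xi|<1 .
$$
By \eqref{eq:sign}, $\sigma_{\omega,t}(x_0,y)=\sign(y-x_0^+)$. Together
with (O2), this gives, for $x\in X_\omega\cap[x_0,x_0+1]$,
$$
\sign(y-x_0^+-1)\leq\sigma_{\omega,t}(x,y)\leq\sign(y-x_0^+).
$$
Now (O3) follows for these values of $x$ and then, by periodicity, for
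all~$x$.

Turning to (O4), we only need to prove the first assertion; the second one
is obtained from it by reversing time. For a small $\eps>0$, take a
$u$-crossing of $\gamma_\eps$ over $\omega$ with head $x$. Stretch it to a
$u$-crossing of the floor $\beta_\eps=\varphi^s_\omega\gamma_\eps$ over
$\omega\cdot s$, and let $x_\eps$ be a head of the result. The two
crossings have a common foot. Hence, by the definition of the sign,
\begin{equation}
\label{eq:transport}
\sigma_{\omega,s+t}(x,y)=\sigma^{\beta_\eps}_{\omega\cdot s,t}(x_\eps,y)
\quad\text{for all } y\in Y_{\omega\cdot(s+t)} .
\end{equation}
Moreover, $\sigma_{\omega,s}(x,y)=\sign(y-x_\eps)$ for all
$y\in Y_{\omega\cdot s}$ by \eqref{eq:sign}. By (O3), $x_\eps$ therefore
remains bounded as $\eps\to 0$. Let $x'$ be a limit point of $x_\eps$. The
floors $\beta_\eps$ eventually lie below any given floor, and so
$x'\in X_{\omega\cdot s}$.

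Fix a small $\eps_0>0$. For $\eps\leq\eta\leq\eps_0$, we have
$x_\eps\in X_{\omega\cdot s}(\beta_\eta)$. Thus the sign is defined along
the entire path $\beta_\eta$, and we can replace $\beta_\eps$ by
$\beta_{\eps_0}$ in \eqref{eq:transport}. Passing to the limit with this
floor fixed, we conclude that
$$
\sigma_{\omega,s+t}(x,y)=\sigma^{\beta_{\eps_0}}_{\omega\cdot s,t}(x',y)
=\sigma_{\omega\cdot s,t}(x',y),
$$
where the last equality holds by the remark preceding the proposition.
\end{proof}

\section{Proofs}
\label{sec:proofs}

We first deduce Theorem \ref{thm:top} from Proposition \ref{prop:order}.
No further plane topology is needed for this. The remaining theorems then
follow quickly.

\subsection{Proof of Theorem \ref{thm:top}}
\label{sec:pf-top}

Fix $t\geq T_1$. We say that two points $x_1$ and $x_2$ of $X_\omega$ are
\emph{$t$-equivalent} if
$\sigma_{\omega,t}(x_1,\cdot)=\sigma_{\omega,t}(x_2,\cdot)$. By (O2), the
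equivalence classes are intersections of $X_\omega$ with intervals, and
hence they are linearly ordered. Two classes are \emph{separated} by
$y\in Y_{\omega\cdot t}$ if $\sigma_{\omega,t}(\cdot,y)$ equals $+1$ on
the left class and $-1$ on the right one. Any two distinct classes are
separated by some $y$.

By (O1)--(O3) and compactness, there is $\delta>0$, depending on $t$, such
that
\begin{equation}
\label{eq:uniform}
\sigma_{\omega,t}(x,y)=\sigma_{\omega',t}(x',y')
\end{equation}
whenever both sides are defined and $d(\omega,\omega')$, $|x-x'|$ and
$|y-y'|$ are less than $\delta$. In particular, points of $X_\omega$ less
than $\delta$ apart are $t$-equivalent. On the other hand, $x$ and $x+1$
are never $t$-equivalent, because $\sigma_{\omega,t}(x,\cdot)$ is not
periodic by (O3). Therefore, the classes can be numbered consecutively by
the integers, and the translation by $1$ shifts this numbering by a
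positive integer. We call this integer the \emph{rank} and denote it by
$q(\omega,t)$. It is the number of distinct functions
$\sigma_{\omega,t}(x,\cdot)$ up to integer translations. The two parts of
(O4) give, for $s,t\geq T_1$,
\begin{equation}
\label{eq:rank}
q(\omega,s+t)\leq q(\omega\cdot s,t)\quad\text{and}\quad
q(\omega,s+t)\leq q(\omega,s).
\end{equation}

To compare the classes over nearby points, fix $\omega_0\in\Omega$. Since
$X$ and $Y$ are closed and periodic, $\omega_0$ has an open neighborhood
$O$, contained in the $\delta$-ball, with the following property. For
$\omega\in O$, every $x\in X_\omega$ is at a distance less than $\delta/2$
from some $\hat x\in X_{\omega_0}$, and every $y\in Y_{\omega\cdot t}$ is
at a distance less than $\delta/2$ from some
$\hat y\in Y_{\omega_0\cdot t}$. The class of $\hat x$ does not depend on
the choice of $\hat x$, and it is a locally constant function of
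$(\omega,x)$.

\begin{Lemma}
\label{lemma:usc}
For $\omega\in O$, we have $q(\omega,t)\leq q(\omega_0,t)$. If equality
holds, then $x\mapsto\hat x$ induces an increasing bijection between the
classes over $\omega$ and those over $\omega_0$.
\end{Lemma}

\begin{proof}
If the classes of $x_1<x_2$ are separated by $y$, then, by
\eqref{eq:uniform}, the classes of $\hat x_1$ and $\hat x_2$ are separated
by $\hat y$ and come in the same order. Thus each class over $\omega$
gives rise to a non-empty set of classes over $\omega_0$. These sets are
disjoint, they are ordered as the classes over $\omega$ are, and the
assignment commutes with integer translations. The inequality follows. In
the case of equality, each of the sets consists of one class and every
class over $\omega_0$ occurs.
\end{proof}

\begin{Lemma}
\label{lemma:const}
There exist $T\geq T_1$ and $q\in\N$ such that $q(\omega,T)=q$ for all
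$\omega\in\Omega$.
\end{Lemma}

\begin{proof}
Let $q=q(\omega_0,t_0)$ be the smallest value of the rank over all
$\omega\in\Omega$ and $t\geq T_1$. By Lemma \ref{lemma:usc},
$q(\omega,t_0)=q$ on an open neighborhood $O$ of $\omega_0$. By minimality
and compactness, there is $S$ such that for every $\omega$ we have
$\omega\cdot s\in O$ for some $s\in[T_1,S]$. Set $T=S+t_0+T_1$. Then, by
\eqref{eq:rank},
\[
q\leq q(\omega,T)\leq q(\omega\cdot s,T-s)\leq q(\omega\cdot s,t_0)=q .
\qedhere
\]
\end{proof}

From now on, $T$ and $q$ are as in Lemma \ref{lemma:const}, and ``class''
means $T$-equivalence class.

Let us construct the map $\psi$. By the two lemmas, $\Omega$ has a finite
open cover $\{O_j\}$ with continuous integer valued functions $n_j$
defined on the part of $X$ over $O_j$, such that $n_j(\omega,\cdot)$
numbers the classes of $X_\omega$ consecutively from left to right. In
particular, $n_j(\omega,x+1)=n_j(\omega,x)+q$, and over $O_i\cap O_j$ the
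difference $n_i-n_j$ depends only on $\omega$. Take a partition of unity
$\{\lambda_j\}$ subordinate to this cover and set
$$
h(\omega,x)=\sum_j\lambda_j(\omega)\,n_j(\omega,x).
$$
This is a continuous function on $X$. On each fiber $X_\omega$, it differs
from a consecutive numbering of the classes by a real constant. Therefore,
$h(\omega,\cdot)$ is constant on classes, and
$$
\psi(\omega):=h(\omega,x) \bmod 1
$$
is independent of $x\in X_\omega$. The map $\psi\colon\Omega\to S^1$ is
continuous, because the compact set $X\cap(\Omega\times[0,1])$ projects
onto $\Omega$. Since $h-qx$ is periodic in $x$,
\begin{equation}
\label{eq:h}
h(\omega,x)=qx+O(1).
\end{equation}
Here and below, $O(1)$ denotes a quantity bounded independently of
$\omega$, $x$ and $t$.

Now fix $\omega\in\Omega$ and $x\in X_\omega$. For every $t\geq T$, use
(O4) to pick $x(t)\in X_{\omega\cdot t}$ with
\begin{equation}
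\label{eq:xt}
\sigma_{\omega,t+T}(x,\cdot)=\sigma_{\omega\cdot t,T}(x(t),\cdot).
\end{equation}
Apply (O3) to both sides. As the set $Y_{\omega\cdot(t+T)}$ meets every
closed interval of length one, the numbers $x+\Xi(\omega,t+T)$ and
$x(t)+\Xi(\omega\cdot t,T)$ differ by at most $5$. Hence
\begin{equation}
\label{eq:xt2}
x(t)=x+\Xi(\omega,t+T)+O(1).
\end{equation}

\begin{Lemma}
\label{lemma:lift}
The function $\ell(t)=h\big(\omega\cdot t,x(t)\big)$ is continuous on
$[T,\infty)$.
\end{Lemma}

Granting this, we can complete the proof. The function $\ell$ is a
continuous lift of $t\mapsto\psi(\omega\cdot t)$ to $\R$. Using
\eqref{eq:h} and \eqref{eq:xt2}, we obtain
$$
\Delta_\psi(\omega,t)-\Delta_\psi(\omega,T)=\ell(t)-\ell(T)
=q\,\Xi(\omega,t+T)+O(1).
$$
The increments of $\psi$ over time intervals of length $T$ are uniformly
bounded. It follows that
\begin{equation}
\label{eq:final}
q\,\Xi(\omega,t)=\Delta_\psi(\omega,t)+O(1)\quad\text{for } t\geq 2T.
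\end{equation}
By (O3), $\Xi(\omega,t)=w(\omega,t,z)$ for a point $z\neq 0$ which stays
in $D\subset U$ during $[0,t]$. This is the assertion of the theorem.

\begin{proof}[Proof of Lemma \ref{lemma:lift}]
Let $t_i\to t$. It suffices to show that $\ell(t_i)\to\ell(t)$ along a
subsequence. Let $y_i^-$ and $y_i^+$ in $Y_{\omega\cdot(t_i+T)}$ separate
the class of $x(t_i)$ from its left and, respectively, right neighbor.
Thus
\begin{equation}
\label{eq:ypm}
\sigma_{\omega\cdot t_i,T}\big(x(t_i),y_i^\pm\big)=\pm1 .
\end{equation}
The sequence $x(t_i)$ is bounded by \eqref{eq:xt2}. Each of the two
neighboring classes has a point within distance $1$ from $x(t_i)$, and so
the sequences $y_i^\pm$ are bounded by (O3). Passing to a subsequence, we
may assume that
$$
x(t_i)\to x^*\in X_{\omega\cdot t}\quad\text{and}\quad
y_i^\pm\to y^\pm\in Y_{\omega\cdot(t+T)} .
$$

Apply Lemma \ref{lemma:usc} to $T$-equivalence at the point
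$\omega_0=\omega\cdot t$. For large $i$, the bijection from that lemma
sends the class of $x(t_i)$ to the class of $x^*$, and neighbors to
neighbors. By \eqref{eq:uniform}, the points $y^\pm$ therefore separate
the class of $x^*$ from its two neighbors. By (O2), this class is the only
one on which $\sigma_{\omega\cdot t,T}(\cdot,y^-)=-1$ and
$\sigma_{\omega\cdot t,T}(\cdot,y^+)=+1$.

On the other hand, by \eqref{eq:xt} and \eqref{eq:ypm}, we have
$\sigma_{\omega,t_i+T}(x,y_i^\pm)=\pm1$. Passing to the limit by (O1) and
using \eqref{eq:xt} again, we see that
$\sigma_{\omega\cdot t,T}(x(t),y^\pm)=\pm1$. Hence $x(t)$ lies in the
class of $x^*$, and $\ell(t_i)\to h(\omega\cdot t,x^*)=\ell(t)$. This
proves the lemma and Theorem \ref{thm:top}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We keep the notation of Section \ref{sec:prelim}. In view of
\eqref{eq:final}, to establish \eqref{eq:main} it is enough to show that
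\begin{equation}
\label{eq:w-theta}
w(\omega,t,z)=\Theta(\omega,t)+o(t),
\end{equation}
uniformly over all non-trivial trajectories staying in $D$ during $[0,t]$.

Fix $L>0$. Since the flow is regular, $w$ is continuous up to the circle
$r=0$. In particular, it is bounded for $z\in D\setminus\{0\}$ and bounded
times. Furthermore, there is $\delta>0$ such that
$$
|w(\omega,L,z)-\Theta(\omega,L)|<2\quad\text{for all }\omega
\text{ and }0<|z|<\delta .
$$
By \eqref{eq:middle}, a trajectory staying in $D$ during $[0,t]$ has
$r<\delta$ during $[T(\delta),\,t-T(\delta)]$. Cut this interval into
pieces of length $L$ and one shorter piece. The function $w$ is additive
along the trajectory, and $\Theta$ is additive up to the error
\eqref{eq:quasi}. Thus
$$
|w(\omega,t,z)-\Theta(\omega,t)|\leq \frac{3t}{L}+c_L,
$$
where $c_L$ is independent of $\omega$, $t$ and $z$. As $L$ is arbitrary,
\eqref{eq:w-theta} follows.

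Finally, for an invariant measure $\mu$ and $t\in\N$, we have
$\int\Delta_\psi(\omega,t)\,d\mu=t\int\Delta_\psi(\omega,1)\,d\mu$.
Integrating \eqref{eq:main}, dividing by $t$ and letting $t\to\infty$, we
conclude that
\[
q\rho(\mu)=\int_\Omega\Delta_\psi(\omega,1)\,d\mu\in\CM(\mu).
\]
This completes the proof of the theorem. \qed

\subsection{Proofs of Theorems \ref{thm:area} and \ref{thm:nls}}

\begin{proof}[Proof of Theorem \ref{thm:area}]
An area preserving flow cannot shrink a neighborhood of the origin
uniformly to a point in either direction of time. Thus the origin is
neither an attractor nor a repeller. If it were locally maximal, Theorem
\ref{thm:main} would give $\rho(\mu)\in\Q\CM(\mu)$ for every $\mu$,
contrary to the assumption. The assertion about invariant graphs follows
by applying this to each side of the graph as in Example \ref{ex:tori}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nls}]
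In the variables $(u,\dot u)$, equation \eqref{eq:nls} is a Hamiltonian
system of the type considered in Example \ref{ex:equil}. Fix an ergodic
measure $\mu$; its support is $\Omega$ by minimality. The rotation number
$\rho_E(\mu)$ is that of the linearized equation, and so it is independent
of $f$.

We use the following fact from \cite{JM} and, for general $\Omega$, from
\cite{Jo}: the function $E\mapsto\rho_E(\mu)$ is continuous and monotone,
and it is constant in a neighborhood of $E$ if and only if
$E\notin\Sigma$. Every level set of this function is therefore an
interval, possibly a point, whose interior is disjoint from $\Sigma$.
Hence the function takes each value at most twice on $\Sigma$, and the set
$$
\Sigma_0=\{E\in\Sigma\mid\rho_E(\mu)\in\Q\CM(\mu)\}
$$
is countable. For $E\in\Sigma\setminus\Sigma_0$, the flow is non-resonant,
and the required solutions are provided by Theorem \ref{thm:area}.
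\end{proof}

\end{document}
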